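\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\dbN{{\mathbb N}}
\def\dbZ{{\mathbb Z}}
\def\calA{{\mathcal A}}
\def\calC{{\mathcal C}}
\def\grB{{\mathfrak B}}
\def\grE{{\mathfrak E}}
\def\grF{{\mathfrak F}}
\def\alp{{\alpha}}
\def\bet{{\beta}}
\def\del{{\delta}}
\def\Del{{\Delta}}
\def\Gam{{\Gamma}}
\def\Ome{{\Omega}}
\def\lam{{\lambda}}
\def\tet{{\theta}}
\def\sig{{\sigma}}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\d{{\,{\rm d}}}
\newcommand{\mmod}[1]{\ ({\rm mod}\ #1)}

\begin{document}
\title[Sums of three like powers]{Sums of three like powers,\\
and the large values of smooth Weyl sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, when $N$ is large, at least $N^{0.9465}$ of the natural numbers up to $N$
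are sums of three positive cubes. The best exponent known previously was $0.91709\ldots$.
For every $k\ge 5$, we show that $\gg N^{3/k-\eps}$ of these numbers are sums of three
positive $k$-th powers, and here the exponent $3/k$ is best possible. Both results rest on
square-root cancellation in the moments of smooth Weyl sums of degree $k$, which we
establish for all orders up to $1+\sqrt{4k+5}$.
\end{abstract}
\maketitle

\section{Introduction}
Let $\nu_{k,s}(N)$ be the number of natural numbers up to $N$ that are sums of $s$
positive integral $k$-th powers. Counting the available summands gives
$\nu_{k,s}(N)\ll N^{s/k}$, and when $k\ge 3$ and $s\le k$ this is expected to be the true
order of magnitude. For two summands the expectation was confirmed by Erd\H os and Mahler
\cite{EM1938}, and one may go on to study the distribution of such sums in short
intervals, as Br\"udern and Wooley do in \cite{BW2015}. For three summands and small $k$,
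even the exponent has remained in doubt.

The most prominent case is that of three cubes. Davenport \cite{Dav1939, Dav1950} proved
that $\nu_{3,3}(N)\gg N^{\bet-\eps}$ with $\bet=13/15$, and later with $\bet=47/54$.
Vaughan \cite{Vau1985, Vau1986, Vau1989} obtained in turn $8/9$, $19/21$ and
$11/12=0.91666\ldots$. Since 1989, progress has come from Wooley's work on fractional
moments \cite{Woo1995, Woo2000, Woo2015}, which culminates in $\bet=0.91709477$ (see
\cite[\S13]{Dav2026} for a recent account). The value $\bet=1$ is known only under unproved
hypotheses on Hasse--Weil $L$-functions, through work of Hooley \cite{Hoo1986, Hoo1997}
and Heath-Brown \cite{HB1998}. Our first theorem closes more than a third of the remaining
gap.

\begin{theorem}\label{theorem1.1}
One has $\nu_{3,3}(N)\gg N^{\bet-\eps}$, where
$$\bet=\frac{24-\sqrt{17}}{21}=0.946518\ldots .$$
\end{theorem}

For slightly larger degrees, the same method reaches the conjectured exponent.

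\begin{theorem}\label{theorem1.2}
Suppose that $s\ge 3$ and $k\ge s^2-s-1$. Then $\nu_{k,s}(N)\gg N^{s/k-\eps}$. In
particular, one has $\nu_{k,3}(N)\gg N^{3/k-\eps}$ for every $k\ge 5$.
\end{theorem}

When $s=3$ and $k$ is large enough, the determinant method gives more, namely an
asymptotic formula. Browning and Heath-Brown \cite{BHB2004} handled $k\ge 33$, and
Salberger \cite{Sal2005} handled $k>25$. To our knowledge, subsequent refinements of that
method do not reach degrees as small as $5$. We do not attain the exponent $3/k$ when $k$
is $3$ or $4$, nor do we remove the factor $N^{-\eps}$.

These theorems are consequences of mean value estimates. Let $\calA(X,R)$ be the set of
natural numbers up to $X$ having no prime factor exceeding $R$, and put
$$f(\alp;X)=\sum_{1\le x\le X}e(\alp x^k)\quad \text{and}\quad
g(\alp;X,R)=\sum_{x\in \calA(X,R)}e(\alp x^k).$$

\begin{theorem}\label{theorem1.3}
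Suppose that $k\ge 3$ and $0<s\le 1+\sqrt{4k+5}$. For each $\eps>0$ there is a number
$\eta>0$ such that, whenever $2\le R\le X^\eta$, one has
$$\int_0^1|g(\alp;X,R)|^s\d\alp \ll X^{s/2+\eps}.$$
\end{theorem}

For cubes, this is square-root cancellation in all moments of order up to $5.123\ldots$.
Such a bound was previously available only for $s\le 4$, where it follows from Hua's lemma.
At $s=5$, for example, the exponent recorded in \cite[Table 1]{Woo2015} is
$2.5878\ldots$. For the sixth moment we prove the following.

\begin{theorem}\label{theorem1.4}
Suppose that $k=3$, and put $\del=(\sqrt{17}-3)/7=0.160443\ldots$. For each $\eps>0$ there
is a number $\eta>0$ such that, whenever $2\le R\le X^\eta$, one has
$$\int_0^1|f(\alp;X)^2g(\alp;X,R)^4|\d\alp \ll X^{3+\del+\eps}.$$
\end{theorem}

Vaughan \cite{Vau1989} obtained a sixth moment estimate with $1/4$ in place of $\del$, and
the corresponding number in \cite[Theorem 1.2]{Woo2015} is $0.24871567$. The latter bound
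is the main input to several other results on cubes, such as the exceptional set estimates
of \cite[Theorem 1.3]{Woo2015}. We do not rework those applications here.

Our argument starts from Vaughan's efficient differencing \cite{Vau1989}, which is the
$p$-adic counterpart of the diminishing ranges used in \cite{BW2015}. We use it in the form
that Wooley \cite{Woo1995} developed for fractional moments. One extracts from a smooth
variable a factor $v$ of size about $M$, and this imposes a congruence modulo $v^k$ on two
other variables. In the cited work, $M$ is determined by the order of the moment. We apply
the process instead to one level set of $g$ at a time, and we let $M$ depend on the level.

The following sketch shows the effect. Suppose that $|g|^2$ is about $XD$ on a set $\grE$,
and that we hope to bound the measure of $\grE$ by $D^{-a}$. For $\alp\in \grE$, the points
$\alp v^k$ tend to lie in the set $\grE'$ on which a Weyl sum of length $X/M$ has square
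at least $D/M$ times its length. Inductively, the measure $\mu'$ of $\grE'$ is at most
$(M/D)^a$. Differencing, with the weight $|g|^2$, shows that the measure of $\grE$ is at
most about
$$D^{-1}\bigl( \mu'+M^{-(k+1)/2}(\mu')^{1/2}\bigr) .$$
The first term is the diagonal contribution. In the usual treatment it is governed by the
typical values of the shorter sum, and this costs a power of $M$. Here it sees only the
large values. With $M=D^{1/a}$, both terms are at most $D^{-a}$ provided that
$a(a-1)\le k+1$. This is the source of the exponent in Theorem \ref{theorem1.3}.

The truncation and the level-dependent choice of $M$ are what is new. The auxiliary lemmata
are versions of devices from \cite{Vau1989}, \cite{Woo1995} and Br\"udern's paper
\cite{Bru1988}, and we include proofs in the forms that we need. Apart from textbook
material, the only result quoted is a theorem of Baker on large cubic Weyl sums, stated in
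\S5. We make no use of the recent work of Chow and Dietmann \cite{CD2026} on Waring's
problem.

Throughout, $X$ is large. A statement involving $\eps$ means that for each $\eps>0$ there
is a number $\eta>0$ such that the statement holds whenever $2\le R\le X^\eta$. Thus powers
of $R$ and of $\log X$ may be absorbed into $X^\eps$. The number $\eta$ and the implicit
constants may depend on $\eps$, on $k$ and on fixed exponents, but on nothing else. We write
$e(z)=e^{2\pi iz}$, and $\tau(n)$ is the number of divisors of $n$. The distance from
$\tet$ to the nearest integer is $\|\tet\|$, while $\|\psi\|_s$ is the norm of $\psi$ in
$L^s[0,1]$. We use without comment the fact that multiplication by a natural number
preserves Lebesgue measure modulo $1$.

\section{Scaffolding}
Fix $k\ge 3$, and put $a=\frac12(1+\sqrt{4k+5})$, so that
\begin{equation}\label{2.1}
a>2\quad \text{and}\quad a(a-1)=k+1.
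\end{equation}
When $b$ is a complex-valued function on $\dbN$ with $|b|\le 1$, write
$$g_b(\alp;Y)=\sum_{1\le x\le Y}b(x)e(\alp x^k).$$
Let $\calC(R)$ be the class of completely multiplicative functions $c$ with $|c|\le 1$ that
vanish at all primes exceeding $R$. Define
$$U_s(Y,R)=\sup_{c\in \calC(R)}\int_0^1|g_c(\alp;Y)|^s\d\alp .$$
Let $\lam_s$ be the infimum of the numbers $\lam\ge 0$ for which there exists $\eta>0$ with
$U_s(X,R)\ll X^\lam$ for $2\le R\le X^\eta$. Then $\lam_s\le s$, and
\begin{equation}\label{2.2}
U_s(Y,R)\ll X^\eps Y^{\lam_s}\quad (1\le Y\le X).
\end{equation}
Indeed, this is trivial for $Y\le X^{\eps/s}$, and for larger $Y$ it follows from the
definition on decreasing $\eta$.

We need a maximal form of these sums. When $p$ is prime, let $c_p$ agree with $c$ on the
integers having no prime factor exceeding $p$, and vanish elsewhere. For $1\le Q\le X$, put
$$G_c(\bet;Q)=\max_{p\le R}\ \max_{1\le Y\le Q}|g_{c_p}(\bet;Y)|.$$

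\begin{lemma}\label{lemma2.1}
Let $s\ge 1$ and $c\in \calC(R)$, and let $\mu$ be a finite Borel measure on $[0,1)$. Then
$$\int G_c(\bet;Q)^s\d\mu(\bet)\ll X^\eps \sup_{c'\in \calC(R)}
\int |g_{c'}(\bet;Q)|^s\d\mu(\bet).$$
In particular, one has $\|G_c(\,\cdot\,;Q)\|_s^s\ll X^\eps Q^{\lam_s}$.
\end{lemma}

\begin{proof}
Replace $Y$ by $\lfloor Y\rfloor+\frac12$. For each natural number $x\le Q$, the integral
$$\frac1\pi \int_{-X^2}^{X^2}x^{it}\,\frac{\sin (t\log Y)}{t}\d t$$
equals $1+O(1/X)$ when $x<Y$, and is $O(1/X)$ when $x>Y$. On writing
$c_{p,t}(x)=c_p(x)x^{it}$, we deduce that
$$G_c(\bet;Q)\ll 1+\sum_{p\le R}\int_{-X^2}^{X^2}|g_{c_{p,t}}(\bet;Q)|
\min\{\log X,|t|^{-1}\}\d t.$$
Each $c_{p,t}$ belongs to $\calC(R)$. So does the function supported at $1$, for which the
exponential sum has modulus $1$. The first claim now follows from Minkowski's inequality,
and the second from (\ref{2.2}).
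\end{proof}

Let $Z\ge 1$ be a parameter, later taken to be a small power of $X$. For $v\in \dbN$, let
$g_b^{[v]}(\alp;Y)$ be the part of the sum $g_b(\alp;Y)$ in which $(x,v)\le Z$. Also, put
$$\Del=\max_{v\le X^2}\tau(v)^2,$$
and note that $\Del\ll X^\eps$.

\begin{lemma}\label{lemma2.2}
Suppose that $b$ is completely multiplicative and $v\le X^2$. Then
$$|g_b(\alp;Y)-g_b^{[v]}(\alp;Y)|\le \Del \max_{m>Z}|g_b(\alp m^k;Y/m)|.$$
\end{lemma}

\begin{proof}
By M\"obius inversion, there is a function $\varpi$ such that $\sum_{m|n}\varpi(m)$ is $1$
for $n>Z$, and $0$ otherwise. It vanishes for $m\le Z$, and $|\varpi(m)|\le \tau(m)$. The
difference in question equals
$$\sum_{m|v}\varpi(m)b(m)g_b(\alp m^k;Y/m),$$
and the lemma follows.
\end{proof}

\section{Congruences and differences}
In this section $|b|\le 1$, and $1\le Y\le X$. For $v\in \dbN$, define
$$K_v(\bet)=\sum_{\substack{1\le x,y\le Y\\ x\equiv y\mmod{v^k}}}b(x)\overline{b(y)}\,
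e\bigl(\bet (x^k-y^k)/v^k\bigr).$$
This function has period $1$. It is also non-negative, since
\begin{equation}\label{3.1}
K_v(\bet)=\sum_{r=1}^{v^k}|S_r(\bet)|^2,\quad \text{where}\quad
S_r(\bet)=\sum_{\substack{1\le x\le Y\\ x\equiv r\mmod{v^k}}}b(x)e(\bet x^k/v^k).
\end{equation}

\begin{lemma}\label{lemma3.1}
Let $\psi$ be a bounded, measurable, non-negative function of period $1$. Suppose that
$l$ and $v$ are coprime natural numbers with $v\le X^2$. Then
$$\int_0^1|g_b^{[v]}(\alp l^k;Y)|^2\psi(\alp v^k)\d\alp \ll
X^\eps Z^{k-1}\int_0^1K_v(\bet l^k)\psi(\bet)\d\bet .$$
\end{lemma}

\begin{proof}
Substitute $\alp=(\bet+j)/v^k$, with $0\le \bet<1$ and $0\le j<v^k$, and sum over $j$ by
orthogonality. Since $(l,v)=1$, the left hand side becomes
\begin{equation}\label{3.2}
\int_0^1\psi(\bet)\sum_{m=1}^{v^k}\biggl| \sum_{\substack{1\le r\le v^k,\ (r,v)\le Z\\
r^k\equiv m\mmod{v^k}}}S_r(\bet l^k)\biggr|^2\d\bet .
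\end{equation}
Suppose that $r_0$ occurs in the innermost sum, and put $d=(r_0,v)$. Any other $r$ that
occurs is divisible by $d$, and satisfies
$$(r/d)^k\equiv (r_0/d)^k\mmod{(v/d)^k}.$$
Here $r_0/d$ is coprime to $v/d$. Hence $r/d$ lies in one of at most $2k^{\omega(v)}$
classes modulo $(v/d)^k$, where $\omega(v)$ is the number of primes dividing $v$. The
innermost sum therefore has at most $2k^{\omega(v)}d^{k-1}\ll X^\eps Z^{k-1}$ terms. Apply
Cauchy's inequality to this sum in (\ref{3.2}), and then use (\ref{3.1}).
\end{proof}

When $1\le M\le X$, we write
\begin{equation}\label{3.3}
K(\bet)=\sum_{M<v\le MR}K_v(\bet)=K_0+F(\bet),
\end{equation}
where the constant $K_0$ is the contribution of the terms with $x=y$. Plainly
$0\le K_0\le MRY$.

\begin{lemma}\label{lemma3.2}
One has $\|F\|_2\ll X^\eps YM^{(1-k)/2}$.
\end{lemma}

\begin{proof}
For $n\ne 0$, let $\rho(n)$ be the number of triples $(x,y,v)$ occurring in (\ref{3.3})
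with $x^k-y^k=nv^k$. Then $\|F\|_2^2\le \sum_n\rho(n)^2$, and
$$\sum_{n\ne 0}\rho(n)\le \sum_{v>M}Y^2v^{-k}\ll Y^2M^{1-k}.$$
It is therefore enough to show that $\rho(n)\ll X^\eps$ for $0<|n|\le X^k$.

Put $\zeta=e(1/k)$. Since $v^k$ divides $x-y$, the integer $(x^k-y^k)/(x-y)$ divides $n$.
Hence $x-\zeta y$ divides $n$ in $\dbZ[\zeta]$. There are at most $\tau(|n|)^k$ ideals
dividing $n$. By the unit theorem, each has $O((\log X)^k)$ generators whose conjugates are
all at most $2X$ in modulus. Finally, as $\zeta$ is not real, the number $x-\zeta y$
determines $x$ and $y$, and these determine $v$.
\end{proof}

\section{The descent of large values}
We now show that a large value of a smooth Weyl sum is inherited by shorter sums. Given
$c\in \calC(R)$ and $1\le M\le X$, put
$$Q=X/M,\quad V=(XM^a)^{1/2}\quad \text{and}\quad G(\bet)=G_c(\bet;Q).$$
Define $G^\sharp(\bet)=G(\bet)$ when $G(\bet)\ge V/(4MR)$, and $G^\sharp(\bet)=0$
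otherwise. Since $(V/M)^2=QM^{a-1}$, Lemma \ref{lemma2.1} gives
\begin{equation}\label{4.1}
\int_0^1G^\sharp(\bet)^t\d\bet \ll X^\eps (QM^{a-1})^{t/2-a}Q^{\lam_{2a}}\quad
(0<t\le 2a).
\end{equation}

\begin{lemma}\label{lemma4.1}
Suppose that $t\ge 1$ and $1\le Y\le X$. Whenever $|g_c(\alp;Y)|\ge V$, one has
$$|g_c(\alp;Y)|^t\ll X^\eps M^{t-1}\sum_{\substack{M<v\le MR\\ c(v)\ne 0}}
G^\sharp(\alp v^k)^t.$$
\end{lemma}

\begin{proof}
Let $p(v)$ denote the least prime factor of $v$. Given $x>M$, multiply together its prime
factors in decreasing order until the product first exceeds $M$. This shows that $x$ has a
unique factorisation $x=uv$ in which $M<v\le Mp(v)$ and no prime factor of $u$ exceeds
$p(v)$. Consequently
$$g_c(\alp;Y)=g_c(\alp;\min\{Y,M\})+\sum_{M<v\le Mp(v)}c(v)\,
g_{c_{p(v)}}(\alp v^k;Y/v).$$
If $c(v)\ne 0$, then $p(v)\le R$, and the last exponential sum is at most $G(\alp v^k)$ in
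modulus. The first term on the right has modulus at most $M\le V/4$. The values of $v$ with
$G(\alp v^k)<V/(4MR)$ contribute at most $V/4$ in total. Therefore
$$|g_c(\alp;Y)|\le 2\sum_{\substack{M<v\le MR\\ c(v)\ne 0}}G^\sharp(\alp v^k),$$
and H\"older's inequality completes the proof.
\end{proof}

The next lemma is the heart of the matter. The parameters $l$ and $d$ are needed only in
\S6, and may be taken to be $1$ on a first reading. Let $l,d\in \dbN$ and
$1\le Y,Y'\le X$, and suppose that $c(v)=0$ whenever $(v,l)>1$. With $|b|\le 1$, write
$$\Phi(\alp)=g_b(\alp l^k;Y),\quad \Phi^{[v]}(\alp)=g_b^{[v]}(\alp l^k;Y)\quad
\text{and}\quad \Gam(\alp)=g_c(\alp d^k;Y').$$
We define $K$ by (\ref{3.3}), with the present $b$, $Y$ and $M$.

\begin{lemma}\label{lemma4.2}
Let $\grE\subseteq [0,1)$ be a measurable set on which $|\Gam|^2\ge XM^a$, and on which
\begin{equation}\label{4.2}
|\Phi|\le 2|\Phi^{[v]}|\quad (1\le v\le X^2).
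\end{equation}
Then, for $t\ge 1$, one has
\begin{equation}\label{4.3}
\int_\grE |\Phi|^2|\Gam|^t\d\alp \ll X^\eps Z^{k-1}M^{t-1}
\int_0^1K(\bet l^k)G^\sharp(\bet d^k)^t\d\bet .
\end{equation}
If in addition $|\Gam|^2<X(2M)^a$ on $\grE$, and $\xi=\max\{0,\lam_{2a}-a\}$, then
\begin{equation}\label{4.4}
\int_\grE |\Phi|^2|\Gam|^{2a-2}\d\alp \ll X^\eps Z^{k-1}YX^{a-1}Q^\xi .
\end{equation}
\end{lemma}

\begin{proof}
Put $\psi(\bet)=G^\sharp(\bet d^k)^t$. By Lemma \ref{lemma4.1} and (\ref{4.2}), the left
hand side of (\ref{4.3}) is
$$\ll X^\eps M^{t-1}\sum_{\substack{M<v\le MR\\ (v,l)=1}}
\int_0^1|\Phi^{[v]}(\alp)|^2\psi(\alp v^k)\d\alp .$$
We apply Lemma \ref{lemma3.1}, and then discard the condition $(v,l)=1$, as we may since
$K_v\ge 0$. This proves (\ref{4.3}).

Now take $t=a$. By (\ref{4.1}) and (\ref{2.1}), we have
$$\|\psi\|_1\ll X^\eps M^{-(k+1)/2}Q^{a/2+\xi}\quad \text{and}\quad
\|\psi\|_2\ll X^\eps Q^{(a+\xi)/2}.$$
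Hence Schwarz's inequality and Lemma \ref{lemma3.2} yield
$$\int_0^1K(\bet l^k)\psi(\bet)\d\bet \le MRY\|\psi\|_1+\|F\|_2\|\psi\|_2
\ll X^\eps YM^{(1-k)/2}Q^{a/2+\xi}.$$
On $\grE$ one has $|\Gam|^{a-2}\ll (XM^a)^{(a-2)/2}$. By (\ref{4.3}), therefore, the left
hand side of (\ref{4.4}) is
\begin{align*}
&\ll X^\eps Z^{k-1}(XM^a)^{(a-2)/2}M^{a-1}YM^{(1-k)/2}(X/M)^{a/2}Q^\xi \\
&=X^\eps Z^{k-1}YX^{a-1}Q^\xi M^{(a^2-a-k-1)/2}.
\end{align*}
The exponent of $M$ vanishes by (\ref{2.1}).
\end{proof}

The estimate (\ref{4.4}) has $Q^\xi$ in place of $X^\xi$, and this forces $\xi$ to vanish.

\begin{lemma}\label{lemma4.3}
One has $\lam_{2a}\le a$.
\end{lemma}

\begin{proof}
Suppose that $\lam_{2a}=a+\xi$ with $\xi>0$, and put
$$M_0=X^{\xi/(2a^2)}\quad \text{and}\quad Z=M_0^{\xi/k}.$$
Let $c\in \calC(R)$, and write $g_c$ for $g_c(\alp;X)$. We divide $[0,1)$ into three parts.

First, let $\grB$ be the set of $\alp$ for which
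$$|g_c(\alp;X)|\le 2\Del \max_{m>Z}|g_c(\alp m^k;X/m)|.$$
Since $a+\xi>2$, it follows from (\ref{2.2}) that
$$\int_\grB |g_c|^{2a}\d\alp \ll X^\eps \sum_{Z<m\le X}(X/m)^{a+\xi}\ll
X^{a+\xi+\eps}Z^{-1}.$$

Next, the set on which $|g_c|^2<XM_0^a$ contributes at most $(XM_0^a)^a=X^{a+\xi/2}$ to the
moment of order $2a$.

The remaining points lie in $O(\log X)$ sets of the shape
$$\grE=\{\alp\in [0,1)\setminus \grB:XM^a\le |g_c|^2<X(2M)^a\},$$
with $M_0\le M\le X$. We apply Lemma \ref{lemma4.2} with $b=c$, $l=d=1$ and $Y=Y'=X$. The
condition (\ref{4.2}) holds outside $\grB$ by Lemma \ref{lemma2.2}. Thus (\ref{4.4}) gives
$$\int_\grE |g_c|^{2a}\d\alp \ll X^{a+\eps}Z^{k-1}(X/M_0)^\xi=X^{a+\xi+\eps}Z^{-1}.$$

These bounds are uniform in $c$, and so
$$U_{2a}(X,R)\ll X^{a+\xi/2}+X^{a+\xi+\eps}Z^{-1}.$$
Since $Z$ is a fixed positive power of $X$, this contradicts the definition of
$\lam_{2a}$.
\end{proof}

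\section{Cubes at the highest levels}
In this section and the next we take $k=3$. By (\ref{2.1}), one has
\begin{equation}\label{5.1}
a(3-a)=2a-4=\sqrt{17}-3=7\del .
\end{equation}
Lemma \ref{lemma4.2} will serve for the levels with $M<X^{1/7}$. All higher levels can be
treated together with $M=X^{1/7}$, because $K$ is then seldom larger than its diagonal
part. This observation, and the splitting of $F$ in the next proof, are due to Vaughan
\cite[\S3]{Vau1989}. Throughout this section we suppose that $b$ is identically $1$, and
that
\begin{equation}\label{5.2}
M=X^{1/7},\quad Q=M^6\quad \text{and}\quad Q\le Y\le X.
\end{equation}

We require the cubic case of a theorem of Baker \cite[Theorem 5.1]{Bak1986}. Let
$\omega>0$, and let $L$ be large in terms of $\omega$. The theorem shows that if
$$\biggl| \sum_{1\le h\le L}e(\phi h^3+\tet h)\biggr| \ge T\ge L^{3/4+\omega},$$
then there is a natural number $q$ with
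\begin{equation}\label{5.3}
q\le L^\omega (L/T)^3\quad \text{and}\quad \|q\phi\|\le L^{\omega-3}(L/T)^3.
\end{equation}

\begin{lemma}\label{lemma5.1}
Given $\eps>0$, there are non-negative functions $B$ and $\Ome$ of period $1$ for which
$$K(\bet)\ll X^\eps \bigl( MY+YM^{-3/2}B(\bet)^{1/2}+(Y/M)^{1/2}\Ome(\bet)^{1/2}\bigr).$$
Here $\|B\|_{3/2}\ll X^\eps M$, and the Fourier coefficients of $\Ome$ satisfy
\begin{equation}\label{5.4}
\widehat\Ome(0)\ll Y\log X\quad \text{and}\quad
\widehat\Ome(n)\ll \tau(|n|)\log X\quad (n\ne 0).
\end{equation}
\end{lemma}

\begin{proof}
We may suppose that $0\le \bet<1$. In view of (\ref{3.3}), it suffices to estimate the part
of $F(\bet)$ with $x>y$. Put $H=YM^{-3}$, and substitute $z=x+y$ and $h=(x-y)/v^3$. Then
$1\le z\le 2Y$ and $1\le h\le H$, and
$$(x^3-y^3)/v^3=\tfrac34hz^2+\tfrac14h^3v^6.$$
The conditions that $\frac12(z\pm hv^3)$ be integers in $[1,Y]$ are detected by the
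integrals
$$\int_0^1e\bigl(\tet(z\pm hv^3)\bigr)\sum_{1\le x\le Y}e(-2\tet x)\d\tet .$$
The sum over $x$ has $L^1$-norm $O(\log X)$. Cauchy's inequality in the variable $h$
therefore gives
\begin{equation}\label{5.5}
F(\bet)\ll (\log X)^2(A_1A_2)^{1/2},
\end{equation}
where
$$A_1=\sup_\tet \sum_{1\le h\le H}\biggl| \sum_{1\le z\le 2Y}
e(\tfrac34\bet hz^2+\tet z)\biggr|^2$$
and
$$A_2=\sup_\tet \sum_{1\le h\le H}\biggl| \sum_{M<v\le MR}
e(\tfrac14\bet h^3v^6+\tet hv^3)\biggr|^2.$$

We begin with $A_1$. Put $J=6HY$. Weyl differencing, the inequality
$\|3\bet hj\|\le 2\|\frac32\bet hj\|$ and the divisor bound show that
$$A_1\ll HY+X^\eps \sum_{1\le m\le J}\min\{Y,\|m\bet\|^{-1}\}.$$
By Dirichlet's theorem, there are coprime integers $r$ and $q$ with $1\le q\le 2J$ and
$|q\bet-r|\le 1/(2J)$. When $q\nmid m$, one has $\|m\bet\|\ge \frac12\|mr/q\|$, and so these
terms contribute $O(J\log X)$ to the sum. When $m=qj$, one has $\|m\bet\|=j|q\bet-r|$. These
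terms contribute
$$\ll (\log X)\min\{JY/q,|q\bet-r|^{-1}\}\ll (\log X)q^{-1}\kappa(\bet-r/q),$$
where $\kappa(\tet)=JY/(1+JY\|\tet\|)$. If $q>Y$, this too is $O(J\log X)$. Thus
\begin{equation}\label{5.6}
A_1\ll X^\eps (HY+\Ome(\bet)),\quad \text{where}\quad
\Ome(\bet)=\sum_{1\le q\le Y}q^{-1}\sum_{r=1}^q\kappa(\bet-r/q).
\end{equation}
Now $\widehat\Ome(n)$ is the product of $\widehat\kappa(n)$ and the number of $q\le Y$ that
divide $n$. Since $\|\kappa\|_1\ll \log X$, we obtain (\ref{5.4}).

We turn to $A_2$. Put $L=M^4$, so that $H\le L$, and define
$$W(\phi)=\sup_\tet \biggl| \sum_{1\le h\le L}e(\phi h^3+\tet h)\biggr| .$$
Let $\omega>0$ be small in terms of $\eps$. Write $W^*(\phi)=W(\phi)$ when
$W(\phi)>L^{3/4+\omega}$, and $W^*(\phi)=0$ otherwise. For $0\le \bet<1$, put
$$B(\bet)=\sum_{M<v_2<v_1\le MR}W^*\bigl(\tfrac14\bet(v_1^6-v_2^6)\bigr),$$
and extend $B$ periodically. We extend the sum over $h$ in $A_2$ to $1\le h\le L$ and open
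the square. This yields
\begin{equation}\label{5.7}
A_2\ll LMR+(MR)^2L^{3/4+\omega}+B(\bet)\ll X^\eps M^5+B(\bet).
\end{equation}
By (\ref{5.3}), when $T\ge L^{3/4+\omega}$, the set of $\phi\in [0,1)$ with $W(\phi)>T$ has
measure $O(L^{3+2\omega}T^{-6})$. Summing over dyadic values of $T$, we find that
$$\int_0^1W^*(\phi)^{3/2}\d\phi \ll L^{3+2\omega}(L^{3/4})^{-9/2}=L^{2\omega-3/8}.$$
For every $n\in \dbN$, the integral of $W^*(\frac14\bet n)^{3/2}$ over $0\le \bet<1$ is at
most four times the integral on the left. Minkowski's inequality now gives
$$\|B\|_{3/2}\ll (MR)^2L^{2\omega-1/4}\ll X^\eps M.$$

Finally, we substitute (\ref{5.6}) into (\ref{5.5}). Alongside the term $HY=Y^2M^{-3}$ we
use (\ref{5.7}), and alongside $\Ome(\bet)$ we use the trivial bound
$A_2\le H(MR)^2=R^2Y/M$. The lemma follows.
\end{proof}

From now on, we write
\begin{equation}\label{5.8}
\chi=\max\{0,\lam_6-3\}\quad \text{and}\quad
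\chi'=\max\bigl\{\del,\ \tfrac47\chi,\ \tfrac1{14}+\tfrac37\chi,\
\tfrac1{21}+\tfrac23\chi\bigr\}.
\end{equation}

\begin{lemma}\label{lemma5.2}
Suppose that {\rm (\ref{5.2})} holds and $c\in \calC(R)$. Then, for all natural numbers
$l,d\le X$, one has
$$M^3\int_0^1K(\bet l^3)G^\sharp(\bet d^3)^4\d\bet \ll YX^{2+\chi'+\eps}.$$
\end{lemma}

\begin{proof}
Let $I_1$, $I_2$ and $I_3$ be the contributions to the left hand side of the three terms
in Lemma \ref{lemma5.1}. By (\ref{4.1}), Lemma \ref{lemma4.3} and (\ref{5.1}),
$$I_1\ll X^\eps M^4Y(QM^{a-1})^{2-a}Q^a=YX^{2+\eps}M^{a(3-a)}=YX^{2+\del+\eps}.$$
Next, H\"older's inequality and Lemma \ref{lemma2.1} show that
$$I_2\ll X^\eps M^{3/2}Y\|B\|_{3/2}^{1/2}\|G\|_6^4\ll X^\eps M^2YQ^{2+2\chi/3}
=YX^{2+4\chi/7+\eps}.$$

For $I_3$ we follow the proof of Br\"udern's pruning lemma \cite[Lemma 2]{Bru1988}. Let
$c'\in \calC(R)$, and interpret $\widehat\Ome(n)$ as $0$ when $n\notin \dbZ$. Then by
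(\ref{5.4}) and (\ref{5.2}),
\begin{align*}
\int_0^1\Ome(\bet l^3)|g_{c'}(\bet d^3;Q)|^2\d\bet &\le \sum_{1\le u_1,u_2\le Q}
\bigl|\widehat\Ome\bigl(d^3(u_1^3-u_2^3)/l^3\bigr)\bigr| \\
&\ll X^\eps (YQ+Q^2)\ll X^\eps YQ.
\end{align*}
Apply Lemma \ref{lemma2.1} to the image of the measure $\Ome(\bet l^3)\d\bet$ under
multiplication by $d^3$ modulo $1$. It shows that the same bound holds with $G(\bet d^3)$
in place of $g_{c'}(\bet d^3;Q)$. Hence, by Schwarz's inequality,
$$I_3\ll X^\eps M^3(Y/M)^{1/2}(YQ)^{1/2}\|G\|_6^3\ll X^\eps M^{5/2}YQ^{2+\chi/2}
=YX^{2+1/14+3\chi/7+\eps}.$$
Each of these three bounds is acceptable, by (\ref{5.8}).
\end{proof}

\section{The sixth moment}
We are ready to estimate
$$I=\int_0^1|f(\alp;X)^2g(\alp;X,R)^4|\d\alp .$$
On considering the underlying Diophantine equations, one sees that
\begin{equation}\label{6.1}
U_6(X,R)\le \int_0^1|g(\alp;X,R)|^6\d\alp \le I.
\end{equation}

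\begin{lemma}\label{lemma6.1}
One has $I\ll X^{3+\chi'+\eps}$.
\end{lemma}

\begin{proof}
Fix a small number $\sig>0$, and put $Z=X^\sig$. Our first task is to arrange that
(\ref{4.2}) holds. For $l\in \dbN$, write $f_l(\alp)=f(\alp l^3;X/l)$, so that $f_l=0$ when
$l>X$. Let $\grF_l$ be the set of $\alp\in [0,1)$ for which $l$ is the least index that
maximises $l^\sig|f_l(\alp)|$. The sets $\grF_l$ with $l\le X$ partition $[0,1)$. On
$\grF_l$, one has
$$|f_1|\le Z|f_l|\quad \text{and}\quad |f_{lm}|\le m^{-\sig}|f_l|\quad (m\in \dbN).$$
Since $\Del Z^{-\sig}\le \frac12$ for large $X$, Lemma \ref{lemma2.2} shows that
(\ref{4.2}) holds on $\grF_l$ with $\Phi=f_l$. Moreover,
\begin{equation}\label{6.2}
I\le Z^2\sum_{l\le X}T_l,\quad \text{where}\quad
T_l=\int_{\grF_l}|f_l(\alp)^2g(\alp;X,R)^4|\d\alp .
\end{equation}

The large values of $l$ are easily dealt with. Hua's lemma \cite[Lemma 2.5]{Vau1997} and
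Schwarz's inequality give $\|f_l\|_6^6\ll X^\eps (X/l)^{7/2}$. The sum of these bounds over
$l>X^{1/7}$ is $O(X^{3+1/7+\eps})$. As the sets $\grF_l$ are disjoint, H\"older's
inequality yields
\begin{equation}\label{6.3}
\sum_{l>X^{1/7}}T_l\ll X^\eps (X^{3+1/7})^{1/3}(X^{3+\chi})^{2/3}\le X^{3+\chi'+\eps}.
\end{equation}

Now suppose that $l\le X^{1/7}$, and put $Y=X/l$. Let $c\in \calC(R)$ be the indicator
function of the integers that are coprime to $l$ and have no prime factor exceeding $R$.
Then
$$g(\alp;X,R)=\sum_d g_c(\alp d^3;X/d),$$
where $d$ runs over the elements of $\calA(X,R)$ all of whose prime factors divide $l$. The
number of such $d$ is at most $X^\eps\prod_{p|l}(1-p^{-\eps})^{-1}\ll X^{2\eps}$. For one
of these values of $d$, therefore, the function $\Gam(\alp)=g_c(\alp d^3;X/d)$ satisfies
\begin{equation}\label{6.4}
T_l\ll X^\eps \int_{\grF_l}|f_l^2\Gam^4|\d\alp .
\end{equation}

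We dissect $\grF_l$ according to the size of $\Gam$. The set on which $|\Gam|^2<X$
contributes at most $X^2\|f_l\|_2^2\le X^2Y$ to the last integral. Next, let $M$ be a power
of $2$ with $1\le M<X^{1/7}$, and let $\grE$ be the subset of $\grF_l$ on which
$XM^a\le |\Gam|^2<X(2M)^a$. By Lemma \ref{lemma4.3}, the estimate (\ref{4.4}) holds with
$\xi=0$. Since $a<3$, we deduce via (\ref{5.1}) that
$$\int_\grE|f_l^2\Gam^4|\d\alp \ll (XM^a)^{3-a}X^\eps Z^2YX^{a-1}
=Z^2YX^{2+\eps}M^{7\del}\le Z^2YX^{2+\del+\eps}.$$
At all remaining points of $\grF_l$ one has $|\Gam|^2\ge XM^a$ with $M=X^{1/7}$. Here we
apply (\ref{4.3}) with $t=4$. The conditions (\ref{5.2}) are met, and so Lemma
\ref{lemma5.2} shows that these points contribute $O(Z^2YX^{2+\chi'+\eps})$.

It now follows from (\ref{6.4}) that $T_l\ll Z^2l^{-1}X^{3+\chi'+\eps}$. Together with
(\ref{6.2}) and (\ref{6.3}), this gives $I\ll X^{3+\chi'+4\sig+\eps}$. Since $\sig$ may be
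taken arbitrarily small, the lemma is proved.
\end{proof}

\section{Proofs of the theorems}

\begin{proof}[The proof of Theorem {\rm \ref{theorem1.3}}]
The indicator function of the integers with no prime factor exceeding $R$ belongs to
$\calC(R)$. The case $s=2a=1+\sqrt{4k+5}$ therefore follows from Lemma \ref{lemma4.3}, and
smaller values of $s$ are covered by H\"older's inequality.
\end{proof}

\begin{proof}[The proof of Theorem {\rm \ref{theorem1.4}}]
By (\ref{6.1}) and Lemma \ref{lemma6.1}, one has $\chi\le \chi'$. According to which term
attains the maximum in (\ref{5.8}), this implies that $\chi$ is at most $\del$, $0$,
$\frac18$ or $\frac17$. Since $\del>\frac17$, we conclude that $\chi\le \del$ in all cases.
It then follows from (\ref{5.8}) that $\chi'=\del$, and Lemma \ref{lemma6.1} gives the
theorem.
\end{proof}

\begin{proof}[The proofs of Theorems {\rm \ref{theorem1.1}} and {\rm \ref{theorem1.2}}]
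Put $X=(N/s)^{1/k}$ and $R=X^\eta$, where $\eta>0$ is small in terms of $\eps$. Then
$\text{card}\,\calA(X,R)\gg X$, by Dickman's theorem. Let $r(n)$ be the number of
representations of $n$ as the sum of the $k$-th powers of $s$ elements of $\calA(X,R)$.
This function is supported on integers counted by $\nu_{k,s}(N)$. Cauchy's inequality and
orthogonality give
$$X^{2s}\ll \Bigl(\sum_n r(n)\Bigr)^2\le \nu_{k,s}(N)\int_0^1|g(\alp;X,R)|^{2s}\d\alp .$$

When $k\ge s^2-s-1$, one has $2s\le 1+\sqrt{4k+5}$. The integral is then $O(X^{s+\eps})$ by
Theorem \ref{theorem1.3}, and Theorem \ref{theorem1.2} follows. When $k=s=3$, the integral
is $O(X^{3+\del+\eps})$ by (\ref{6.1}) and Theorem \ref{theorem1.4}. Hence
$\nu_{3,3}(N)\gg N^{1-\del/3-\eps}$. Since $1-\del/3=(24-\sqrt{17})/21$, this proves
Theorem \ref{theorem1.1}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bak1986}
R. C. Baker, \emph{Diophantine inequalities}, London Math. Soc. Monographs (N.S.)
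\textbf{1}, Oxford University Press, Oxford, 1986.

\bibitem{BHB2004}
T. D. Browning and D. R. Heath-Brown, \emph{Equal sums of three powers}, Invent. Math.
\textbf{157} (2004), 553--573.

\bibitem{Bru1988}
J. Br\"udern, \emph{A problem in additive number theory}, Math. Proc. Cambridge Philos.
Soc. \textbf{103} (1988), 27--33.

\bibitem{BW2015}
J. Br\"udern and T. D. Wooley, \emph{Additive representation in short intervals, II: sums
of two like powers}, arXiv:1506.01902.

\bibitem{CD2026}
S. Chow and R. Dietmann, \emph{A linear bound in Waring's problem}, arXiv:2611.29821.

\bibitem{Dav1939}
H. Davenport, \emph{On Waring's problem for cubes}, Acta Math. \textbf{71} (1939),
123--143.

\bibitem{Dav1950}
H. Davenport, \emph{Sums of three positive cubes}, J. London Math. Soc. \textbf{25}
(1950), 339--343.

\bibitem{Dav2026}
M. Davidson, \emph{Linear bounds and restricted moments in Waring's problem},
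arXiv:2611.38306.

\bibitem{EM1938}
P. Erd\H os and K. Mahler, \emph{On the number of integers which can be represented by a
binary form}, J. London Math. Soc. \textbf{13} (1938), 134--139.

\bibitem{HB1998}
D. R. Heath-Brown, \emph{The circle method and diagonal cubic forms}, Phil. Trans. Roy.
Soc. London Ser. A \textbf{356} (1998), 673--699.

\bibitem{Hoo1986}
C. Hooley, \emph{On Waring's problem}, Acta Math. \textbf{157} (1986), 49--97.

\bibitem{Hoo1997}
C. Hooley, \emph{On Hypothesis $K^*$ in Waring's problem}, Sieve methods, exponential sums,
and their applications in number theory, Cambridge University Press, 1997, pp.~175--185.

\bibitem{Sal2005}
P. Salberger, \emph{Counting rational points on hypersurfaces of low dimension}, Ann. Sci.
\'Ecole Norm. Sup. (4) \textbf{38} (2005), 93--115.

\bibitem{Vau1985}
R. C. Vaughan, \emph{Sums of three cubes}, Bull. London Math. Soc. \textbf{17} (1985),
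17--20.

\bibitem{Vau1986}
R. C. Vaughan, \emph{On Waring's problem for cubes}, J. reine angew. Math. \textbf{365}
(1986), 122--170.

\bibitem{Vau1989}
R. C. Vaughan, \emph{A new iterative method in Waring's problem}, Acta Math. \textbf{162}
(1989), 1--71.

\bibitem{Vau1997}
R. C. Vaughan, \emph{The Hardy-Littlewood method}, 2nd edition, Cambridge University
Press, Cambridge, 1997.

\bibitem{Woo1995}
T. D. Wooley, \emph{Breaking classical convexity in Waring's problem: sums of cubes and
quasi-diagonal behaviour}, Invent. Math. \textbf{122} (1995), 421--451.

\bibitem{Woo2000}
T. D. Wooley, \emph{Sums of three cubes}, Mathematika \textbf{47} (2000), 53--61.

\bibitem{Woo2015}
T. D. Wooley, \emph{Sums of three cubes, II}, Acta Arith. \textbf{170} (2015), 73--100.

\end{thebibliography}
\end{document}
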